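\documentclass[aps,prl,twocolumn,nofootinbib,letterpaper]{revtex4}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{A Uniform Damping Bound for the Quasinormal Modes of Kerr-Newman Spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The coupled gravitational and electromagnetic perturbations of a subextremal Kerr-Newman black hole are now known to have no growing modes. This leaves open how slowly a mode can decay, and what happens at extremality. We prove that every quasinormal mode decays at a rate of at least $c\kappa$, where $\kappa$ is the surface gravity. For any $Q_0<M$, a single constant $c>0$ serves for all charges $0<|Q|\le Q_0$, all subextremal spins, and all multipoles and overtones. We also prove that rotating, charged, extremal black holes are mode stable away from the zero and superradiant threshold frequencies. Finally, we prove that zero damping modes exist for every $0<|Q|<M$, which shows that the bound has the optimal order in $\kappa$.
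\end{abstract}

\maketitle

{\it Introduction.---}
A disturbed black hole relaxes through damped oscillations, its quasinormal modes (QNMs)~\cite{Berti}. For the Kerr-Newman (KN) black hole, with mass $M$, spin parameter $a$ and charge $Q$, each mode involves both the metric and the Maxwell field~\cite{Chandra}. The two most basic questions about this spectrum are whether a mode can grow, and how long a decaying mode can live.

Both questions are most delicate near extremality, $a^2+Q^2=M^2$, where the surface gravity $\kappa$ vanishes. In the Kerr case a family of zero damping modes (ZDMs) approaches the real axis in this limit, with decay rates proportional to $\kappa$~\cite{Detweiler,HodZDM,Yang}. Hod has argued on thermodynamic grounds that some mode of any black hole decays at a rate no greater than $\kappa/2$~\cite{HodBound}. A bound in the opposite direction is a statement about the entire spectrum, so it cannot be obtained by computing finitely many modes.

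Pani, Berti and Gualtieri found no unstable KN modes at slow rotation~\cite{Pani}. Mark, Yang, Zimmerman and Chen computed the frequencies of eight modes to first order in $Q^2/M^2$ at arbitrary spin~\cite{Mark}. They too found no instability, but observed that near extremality the charge correction is as large as the decay rate itself. They left the stability of nearly extremal KN black holes, and the existence of their ZDMs, as open problems. Evidence for both followed in Refs.~\cite{Dias,ZM}.

Hintz recently separated the coupled equations, and excluded real frequencies with a Whiting transform~\cite{Hintz,Whiting}. Xu, Sang and Dai~\cite{Xu} and Guo, Wang and Liu~\cite{Guo} then excluded growing modes. These theorems assume $a^2+Q^2<M^2$, and they do not bound the decay rates from below. The separated equations have also been solved numerically~\cite{DCH}, and Di Russo and Bini have derived ZDM frequencies from them by matched asymptotic expansions~\cite{DRB}. For uncharged black holes, Teixeira da Costa proved extremal mode stability~\cite{TdC}, and Dyatlov analyzed the decay of high-frequency scalar waves at fixed subextremal spin~\cite{Dyatlov}.

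In this paper we prove three results. Result~1 extends mode stability to extremal KN black holes. Result~2, the main one, bounds the decay rate of every mode from below by a fixed multiple of $\kappa$, uniformly as extremality is approached. To our knowledge no such bound was known. Result~3 proves that the ZDMs exist and obey the frequency condition given by asymptotic matching. All of the arguments are analytic, and none requires small charge or slow rotation.

{\it Problem.---}
We set $M=1$, take $a\ge0$ and $0<Q<1$, and write
\begin{equation}
x=r-1,\quad \eps=\sqrt{1-a^2-Q^2},\quad \Delta=x^2-\eps^2 .
\end{equation}
The horizon is at $x=\eps$. Its angular velocity is $\Omega_H=a/(2-Q^2+2\eps)$, and $\kappa=\eps/(2-Q^2+2\eps)$. Perturbations are proportional to $e^{-i\omega t+im\phi}$ with $\omega=\omega_R-i\omega_I$.

The radiative Newman-Penrose quantities obey two first-order systems~\cite{Chandra}, one for each sign $\varsigma=\pm1$ of the spin weight. Define
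\begin{gather}
\gamma_1=\frac{1+Q^2}{1-Q^2},\quad \gamma_2=\frac{2Q}{1-Q^2},\quad k=(2-Q^2)\omega-am,\nonumber\\
s=\tfrac32\varsigma,\qquad \beta=s+2i\omega,\qquad b=s/Q+2iQ\omega .
\end{gather}
Hintz~\cite{Hintz} found an invertible, pointwise linear change of variables that reduces each system to
\begin{align}
\Delta f'&=-Nf+\sqrt\Delta\,[\gamma_2\omega x-i(b+\lambda)]\,g,\nonumber\\
\Delta g'&=Ng+\sqrt\Delta\,[\gamma_2\omega x-i(b-\lambda)]\,f,
\label{radial}
\end{align}
where $N=i\gamma_1\omega\Delta+\beta x+ik$. In his notation $(f,g)$ is $(z_2,-z_1)$ for $\varsigma=1$ and $(z_1,z_2)$ for $\varsigma=-1$. The reduction is an algebraic identity in the region $\Delta>0$, and his integrating factor has determinant $Q^2-1$, so it remains valid at $\eps=0$.

The constant $\lambda$ is an eigenvalue of $\cA=\cA_0+\omega\cB$ on $L^2((0,\pi),d\theta;\mathbb C^2)$. In terms of Pauli matrices~\cite{Guo},
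\begin{align}
\cA_0&=\mathcal T+\frac{3\sigma_1}{2Q},\quad
\mathcal T=i\sigma_3\partial_\theta-\frac{\frac32\cos\theta+\varsigma m}{\sin\theta}\sigma_2,\nonumber\\
\cB&=\varsigma a\,(\gamma_1\sin\theta\,\sigma_2+\gamma_2\cos\theta\,\sigma_1).
\end{align}
The operator $\cA_0$ is self-adjoint on its maximal domain and has a complete set of eigenfunctions~\cite{Hintz}. Its eigenvalues are
\begin{equation}
\pm\sqrt{9/(4Q^2)+L},\qquad L=(\ell-1)(\ell+2),
\label{static}
\end{equation}
with $\ell\ge\max(1,|m|)$, and only the negative sign occurs for $\ell=1$~\cite{DRB}.

Let $E=\exp\int(\beta x+ik)\,dx/\Delta$. A solution of Eq.~\eqref{radial} is ingoing if $Ef$ and $Eg/\sqrt\Delta$ extend smoothly to $x=\eps$, which expresses regularity on the future horizon~\cite{Hintz}. It is outgoing if its analytic continuation decays as $x\to\infty$ along $\arg x=\pi/2-\arg\omega$. This selects the behavior $e^{i\omega r}$, and it is the property used in Ref.~\cite{Mark}. We allow $-\pi/2\le\arg\omega\le3\pi/2$, so both sides of the usual branch cut are included. We call $\omega\ne0$ a QNM frequency if, for some $\varsigma$, $m$ and eigenvalue $\lambda$, there is a nonzero solution that is both ingoing and outgoing.

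For $\omega_I\le0$ nothing is lost by considering separated solutions. An unseparated mode obeys Eq.~\eqref{radial} with $\cA$ in place of $\lambda$~\cite{Hintz,Guo}. Since $\cA_0^{-1}$ is Hilbert-Schmidt and $\cB$ is bounded, the generalized eigenvectors of $\cA^\dagger$ are complete by Keldysh's theorem~\cite{GK}. If there is no separated mode, the projections onto the successive members of each Jordan chain vanish in turn, and the unseparated mode is zero.

{\it Master Equation.---}
Following the strategy of Refs.~\cite{Whiting,Hintz,TdC}, we take a Laplace transform in $x$. We call the new variable $z$, and from here on $t$ denotes $\ln z$. We show in the first Appendix that Eq.~\eqref{radial} becomes
\begin{gather}
\Phi_{tt}+W\Phi=0,\nonumber\\
W=\eps^2\omega^2z^2+2\omega kz+4\omega^2-\Lambda\xi+h(z,\lambda),
\label{master}
\end{gather}
where $\xi=z/(z+2)$, $\eta=z/(z+1+\gamma_1)$, and
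\begin{align}
\Lambda={}&\lambda^2-\frac{9}{4Q^2}+\frac94+2am\omega(\gamma_1-1)-a^2\omega^2\gamma_2^2,\label{Lambda}\\
h={}&\tfrac94\xi(1-\xi)+Q\lambda\,\xi(1-\eta)\nonumber\\
&-\tfrac14(\xi-\eta)(2-\xi-3\eta).
\end{align}
A QNM yields a nonzero solution such that
\begin{align}
&z^{2i\omega}\Phi\ \text{ is analytic at }z=0,\nonumber\\
&\Phi\to0\ \text{ as }z\to\infty\text{ along }\arg z=\tfrac\pi2-\arg\omega .
\label{bc}
\end{align}
For $\eps>0$ the converse holds as well. For $\eps=0$ we assume $\omega_I\le0$ and $k\neq0$. As a check, when $a=0$ and $Q\to0$, Eq.~\eqref{master} is the Regge-Wheeler equation for $\sqrt{r}\,\Phi$ with $r=z+2$, for spin $2$ if $\lambda>0$ and spin $1$ if $\lambda<0$.

The standard theory of irregular singular points~\cite{Olver} turns the second condition into
\begin{equation}
\Phi\sim\begin{cases}
z^{ik/\eps-1/2}\,e^{i\eps\omega z},&\eps>0,\\
z^{-1/4}\exp\big(-2\sqrt{-2ik}\sqrt{-i\omega z}\big),&\eps=0,
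\end{cases}
\label{asym}
\end{equation}
up to a constant, for $0\le\arg(\omega z)\le\pi$, with principal square roots.

To control $\lambda$ at complex frequency we take expectation values in its normalized eigenfunction $\chi$. Direct calculation gives the anticommutators
\begin{align}
\{\mathcal T,\sin\theta\,\sigma_2\}&=(\sigma_1-3)\cos\theta-2\varsigma m,\label{anti}\\
\{\cA_0,\cB\}&=\cC-2am\gamma_1,\nonumber
\end{align}
where $\cC=\varsigma a(3\cos\theta+\gamma_1\cos\theta\,\sigma_1+\gamma_2\sin\theta\,\sigma_2)$ is bounded and Hermitian. In particular $\cB$ preserves the domain of $\cA_0$. Also $\cB^2=a^2(\gamma_2^2+\sin^2\theta)$ and $\cA_0^2=\mathcal T^2+9/(4Q^2)$. Put $J^2=\|\mathcal T\chi\|^2+9/4$ and $\Sigma=\|\chi\sin\theta\|\le1$. From $\lambda=\langle\cA\rangle$ and $\lambda^2=\langle\cA^2\rangle$ we obtain
\begin{align}
\lambda&=\langle\cA_0\rangle+\omega\langle\cB\rangle,\nonumber\\
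\Lambda&=J^2+\omega(\langle\cC\rangle-2am)+a^2\Sigma^2\omega^2 .
\label{expect}
\end{align}
The Cauchy-Schwarz inequality and Eq.~\eqref{anti} give
\begin{equation}
Q|\langle\cA_0\rangle|\le J,\qquad |m|\le J\Sigma+2 .
\label{mbound}
\end{equation}
Thus $W=-W_0+\omega W_1+\omega^2W_2$, with coefficients that are real for $z>0$:
\begin{align}
W_0&=J^2\xi-h(z,\langle\cA_0\rangle),\nonumber\\
W_1&=-2amz+(2am-\langle\cC\rangle)\xi+Q\langle\cB\rangle\xi(1-\eta),\nonumber\\
W_2&=\eps^2z^2+2(2-Q^2)z+4-a^2\Sigma^2\xi .
\label{pencil}
\end{align}
On $z>0$ these satisfy
\begin{equation}
W_0\ge\tfrac32\xi,\qquad W_2\ge3 .
\label{positive}
\end{equation}
The second inequality is immediate. By the spectral theorem, it suffices to check the first when $\chi$ is an eigenfunction of $\cA_0$, with $\lambda$ given by Eq.~\eqref{static}. Since $0<\eta\le\xi<1$, we then have $W_0\ge\xi\,[L-Q\lambda(1-\eta)+\frac74\xi]$. If $\lambda<0$, then $Q\lambda\le-\frac32$ and the bracket is at least $\frac32$. If $\lambda>0$, then $L\ge4$ and the bracket is at least $L-\sqrt{L+9/4}\ge\frac32$.

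{\it Extremal Kerr-Newman.---}
The inequalities~\eqref{positive} do not degenerate at $\eps=0$. We can therefore carry the energy argument of Refs.~\cite{Whiting,Guo} and the flux argument of Refs.~\cite{Hintz,TdC} over to extremal KN black holes.

\smallskip
\noindent{\bf Result 1.} {\it Let $0<Q<1$ and $a^2+Q^2\le1$. There are no QNMs with $\omega_I<0$. There are none with real $\omega\ne0$, provided that $\omega\neq m\Omega_H$ in the extremal case.}
\smallskip

Only the extremal case is new. If $\omega_I<0$, then $\omega$ and $k$ both lie in the upper half plane. By Eqs.~\eqref{bc} and~\eqref{asym}, $\Phi$ decays at both ends of the real $t$ axis, and
\begin{equation}
\int\big(|\Phi_t|^2+W_0|\Phi|^2\big)dt=\int(\omega W_1+\omega^2W_2)|\Phi|^2dt .
\end{equation}
After division by $\omega$, the left side has negative imaginary part and the right side has positive imaginary part, which is impossible.

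If $\omega$ is real, so is $W$, and the flux $\cF=\Im(\Phi_t\bar\Phi)$ is constant. As $z\to0$ we have $\Phi\sim Cz^{-2i\omega}$ with $C\ne0$, so $\omega\cF=-2\omega^2|C|^2<0$. As $z\to\infty$, Eq.~\eqref{asym} gives $\omega\cF>0$ if $\eps>0$ or $\omega k>0$. In the remaining case, $\eps=0$ and $\omega k<0$, the solution decays and $\cF=0$. Either way we have a contradiction.

{\it Damping Bound.---}
Our main result is that the region free of modes extends below the real axis, by an amount that does not depend on the mode.

\smallskip
\noindent{\bf Result 2.} {\it For each $Q_0<1$ there is a constant $c>0$ such that every QNM of every KN black hole with $0<Q\le Q_0$ and $a^2+Q^2<1$ satisfies}
\begin{equation}
\omega_I\ge c\,\kappa .
\label{gap}
\end{equation}

Since $\kappa\ge\eps/4$, this gives $\omega_I\ge(c/4)\sqrt{1-a^2-Q^2}$. The bound holds throughout the weakly charged, nearly extremal regime where the expansion of Ref.~\cite{Mark} was inconclusive.

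A decaying mode grows along the real $t$ axis, so the proof uses complex paths $t(\tau)$. For any multiplier $\mu(\tau)$, with a dot denoting $d/d\tau$, Eq.~\eqref{master} implies
\begin{align}
-\frac{d}{d\tau}\Im(\mu\Phi_t\bar\Phi)={}&-\Im(\mu/\dot t)\,|\dot\Phi|^2+\Im(\mu\dot tW)\,|\Phi|^2\nonumber\\
&-\Im(\dot\mu\,\Phi_t\bar\Phi).
\label{identity}
\end{align}
The boundary condition at $z=0$ makes $\Im(\mu\Phi_t\bar\Phi)$ negative at a suitable starting point. If $\Phi$ decays along the path and the right side has positive integral, there can be no mode.

Two features of $W$ make this work uniformly. At high frequency it is essentially a convex function of $z$, so there is a single potential barrier. In addition, a decay rate $\omega_I\ll\kappa$ changes $W$ near the barrier by much less than $\eps|\omega|z$. That is the scale which the uncertainty principle associates with the term $\eps^2\omega^2z^2$. The complete proof is in the second Appendix.

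{\it Nearly Extremal Kerr-Newman.---}
We now fix $Q\in(0,1)$ and $m\ge1$, and let $\eps\to0$, so that $a\to a_0=\sqrt{1-Q^2}$. The extremal threshold frequency is $\omega_0=ma_0/(2-Q^2)$. Let $\lambda_0$ be any eigenvalue of $\cA$ at $(a_0,\omega_0)$. It is real, and it is simple because only one local solution is square-integrable at $\theta=0$. It therefore continues to a branch $\lambda$ that is analytic in $a\omega$. The limit of $\Lambda-4\omega^2$ on this branch is
\begin{equation}
\nu^2=\lambda_0^2-\frac{9}{4Q^2}+\frac94-4a_0^2\omega_0^2 .
\label{nu}
\end{equation}
We take either $\nu\ge0$ or $\nu=i\delta$ with $\delta>0$, and define
\begin{equation}
\cG(\nu)=\frac{\Gamma(2\nu)^2\,(\nu-Q\lambda_0+2ia_0^2\omega_0)}{\Gamma(\nu-\frac32-2i\omega_0)\,\Gamma(\nu+\frac32-2i\omega_0)} .
\end{equation}

\noindent{\bf Result 3.} {\it Write the QNM frequencies on this branch as $\omega=\omega_0+\kappa w$. If $\nu\ge0$, then as $\eps\to0$ the values of $w$ converge to
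\begin{equation}
w_n=-i\left(n+\tfrac12+\nu\right),\qquad n=0,1,2,\dots
\label{zdm}
\end{equation}
If $\nu=i\delta$, they converge to the infinitely many roots of
\begin{equation}
\frac{\Gamma(\frac12+i\delta-iw)}{\Gamma(\frac12-i\delta-iw)}=\frac{\cG(i\delta)}{\cG(-i\delta)}\lim\,(-4i\omega_0\eps)^{-2i\delta}
\label{principal}
\end{equation}
along any sequence $\eps\to0$ for which the limit exists.}
\smallskip

Convergence means that a disc whose boundary avoids the limiting values eventually contains as many modes as limiting values, counted with multiplicity. These formulas generalize the Kerr condition of Refs.~\cite{Detweiler,Yang}. Asymptotic matching for KN was carried out in Ref.~\cite{DRB}, so our contribution here is the proof. Earlier existence proofs for ZDMs, such as Ref.~\cite{Joykutty}, treat scalar fields on spherically symmetric backgrounds.

Let $\Phi_L$ and $\Phi_R$ obey the first and second conditions of Eq.~\eqref{bc}. With $\zeta=-2i\eps\omega z$, we normalize them by $\Phi_L\sim z^{-2i\omega}$ and $\Phi_R\sim\zeta^{ik/\eps-1/2}e^{-\zeta/2}$. Their Wronskian is holomorphic in $w$, and we evaluate it at the point of the ray $\zeta>0$ where $|z|=\eps^{-1/2}$. For $w$ in a compact set, $k/\eps=w+O(\eps)$ and $\Lambda-4\omega^2=\nu^2+O(\eps)$.

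For $|z|\le\eps^{-1/2}$, the potential differs by $O(\eps+\eps|z|)$ from its value at $\eps=0$, $\omega=\omega_0$. Let $\Phi_L^0$ be the corresponding solution. For $|z|\ge\eps^{-1/2}$,
\begin{equation}
W=-\tfrac14\zeta^2+\frac{ik}{\eps}\zeta-(\Lambda-4\omega^2)+O(\eps/\zeta),
\end{equation}
and we compare $\Phi_R$ with the Whittaker function $\Phi_R^0=\zeta^{-1/2}\mathrm W_{iw,\nu}(\zeta)$. By the Frobenius series at the origin and the Volterra equation at infinity~\cite{Olver}, the Cauchy data of $\Phi_L$ at $|z|=1$ and of $\Phi_R$ at $\zeta=1$ differ from those of $\Phi_L^0$ and $\Phi_R^0$ by $O(\eps)$.

Between these two points the integral of $|W+\nu^2|\,|dt|$ is bounded, and the propagator of $\Phi_{tt}=\nu^2\Phi$ is $O(e^{(\Re\nu+1/4)|t|})$. The differences between the true and comparison potentials have integrals $O(\eps^{1/2})$ up to the matching point. By Gronwall's inequality, each solution and its derivative are $O(\eps^{-\Re\nu/2-1/8})$ there, and the errors are smaller by a factor $\eps^{1/2}$. Replacing $\Phi_{L,R}$ by $\Phi^0_{L,R}$ thus changes the Wronskian by $O(\eps^{1/4-\Re\nu})$.

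Suppose that $\nu>0$. Infinity is a regular singular point of the equation for $\Phi_L^0$, so $\Phi_L^0=z^\nu[c_++o(1)]$. Here $c_+\ne0$, since otherwise its conserved flux $-2\omega_0$ would vanish. At small $\zeta$~\cite{DLMF},
\begin{equation}
\Phi_R^0=\zeta^{-\nu}\left[\frac{\Gamma(2\nu)}{\Gamma(\frac12+\nu-iw)}+o(1)\right].
\label{smallzeta}
\end{equation}
Hence $\eps^\nu$ times the Wronskian converges locally uniformly to a nonzero multiple of $1/\Gamma(\frac12+\nu-iw)$, and Hurwitz's theorem gives Eq.~\eqref{zdm}.

For $\nu=0$ the leading terms are $c_+\ln z$, again with $c_+\ne0$, and $-\ln\zeta/\Gamma(\frac12-iw)$. The Wronskian is then $c_+\ln\eps/\Gamma(\frac12-iw)+O(1)$, and the same conclusion follows.

For $\nu=i\delta$ we have $\Phi_L^0=c_+z^\nu+c_-z^{-\nu}+o(1)$, and Eq.~\eqref{smallzeta} acquires a second term with $\nu\to-\nu$. With the coefficients $c_\pm$ of Eq.~\eqref{cpm} below, the Wronskian is a constant multiple of
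\begin{equation}
\sum_\pm\pm\frac{\cG(\pm i\delta)\,(-4i\omega_0\eps)^{\mp i\delta}}{\Gamma(\frac12\pm i\delta-iw)}+o(1).
\end{equation}
Hurwitz's theorem gives Eq.~\eqref{principal}. The limit is a nonzero entire function of order at most one that decays faster than any exponential as $w\to+i\infty$. By Hadamard's factorization theorem it has infinitely many zeros, which completes the proof.

The right side of Eq.~\eqref{principal} has modulus
\begin{equation}
e^{-\pi\delta}\,\frac{\cosh\pi(\delta-2\omega_0)}{\cosh\pi(\delta+2\omega_0)} .
\label{modulus}
\end{equation}
When it is negligible, Eq.~\eqref{principal} reduces to the familiar $w=-\delta-i(n+\frac12)$. Together, Results~2 and~3 show that for every $0<Q<1$ the infimum of $\omega_I$ over the whole spectrum lies between two positive multiples of $\kappa$ as extremality is approached.

{\it Future Work.---}
Our proof of Eq.~\eqref{gap} is by contradiction and gives no value for $c$. It would be interesting to find the optimal constant, and to decide whether it stays positive as $Q_0\to1$, where $\gamma_1$ and $\gamma_2$ diverge. Result~3 also omits $m=0$, for which the threshold frequency coincides with the branch point $\omega=0$.

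All of our statements concern modes of the radiative system. They do not imply decay of general perturbations, and they are compatible with power-law tails and with the instability of extremal horizons~\cite{Aretakis}. Adding a source to Eq.~\eqref{identity} may lead to resolvent estimates that are uniform in $\kappa$, which would be a step toward the time-domain problem.

\onecolumngrid
\appendix

\section{The Laplace Transform of the Radial System}

{\it The transformed equation.---}
In terms of $u=g/E$ and $v=f/(E\sqrt\Delta)$, Eq.~\eqref{radial} reads
\begin{align}
(\partial_x-i\gamma_1\omega)u&=[\gamma_2\omega x-i(b-\lambda)]\,v,\nonumber\\
(\partial_x+i\gamma_1\omega)(\Delta v)+[(2\beta-1)x+2ik]\,v&=[\gamma_2\omega x-i(b+\lambda)]\,u .
\label{uv}
\end{align}
Let $(U,V)=\int e^{i\omega(z+1)x}(u,v)\,dx$, where the integral is specified below so that no boundary terms arise. With $Y=z+1+\gamma_1$,
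\begin{align}
\omega YU&=(\gamma_2\partial_z+b-\lambda)V,\nonumber\\
(Y-2\gamma_1)(V''+\eps^2\omega^2V)-(2\beta-1)V'+2\omega kV&=-\omega(\gamma_2\partial_z+b+\lambda)U .
\label{UV}
\end{align}
Put $p=z(z+2)/Y$ and $n=s/(z+2)+2i\omega/z$. Using $\gamma_1^2-\gamma_2^2=1$ and $b\gamma_2=s(\gamma_1+1)+2i\omega(\gamma_1-1)$, we find $p=Y-2\gamma_1+\gamma_2^2/Y$ and $pn=\beta-b\gamma_2/Y$. Eliminating $U$ then gives
\begin{equation}
(pV')'-2pnV'+\left[\eps^2\omega^2(Y-2\gamma_1)+2\omega k+\frac{b^2-\lambda^2}{Y}-\frac{\gamma_2(b-\lambda)}{Y^2}\right]V=0 .
\end{equation}
This is the Fourier transformed equation of Ref.~\cite{Hintz} in a rescaled variable. The substitution $V=(z+2)^sz^{2i\omega}\varphi$ removes the second term and adds $(pn)'-pn^2=b\gamma_2/Y^2-pn^2$ to the bracket. We simplify with
\begin{gather}
b^2-z(z+2)n^2=\frac{9}{4Q^2}-4Q^2\omega^2-\frac94\xi+\frac{4\omega^2}{\xi},\qquad \frac{\gamma_2}{Y}=Q(1-\eta),\nonumber\\
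Y(Y-2\gamma_1)=z(z+2)-\gamma_2^2,\qquad 2(2-Q^2)(\gamma_1-1)=4Q^2+(a^2+\eps^2)\gamma_2^2,
\end{gather}
and obtain
\begin{equation}
Y(p\varphi')'+\left[\eps^2\omega^2z(z+2)+2\omega k(z+2)+\frac{4\omega^2}{\xi}-\Lambda+\frac94(1-\xi)+Q\lambda(1-\eta)\right]\varphi=0 .
\end{equation}
Multiplying by $\xi$ and setting $\Phi=[(z+2)/Y]^{1/2}\varphi$ gives Eq.~\eqref{master}. The last term of $h$ comes from this rescaling, whose logarithmic $t$ derivative is $(\xi-\eta)/2$. The first condition in Eq.~\eqref{bc} says that $V$ is analytic at $z=0$.

\medskip
{\it Boundary conditions for $\eps>0$.---}
A solution is ingoing when $(x-\eps)^{-\alpha_H}v$ and $(x-\eps)^{-\alpha_H-1}u$ are analytic at the horizon, where
\begin{equation}
\alpha_H=-s-\tfrac12-i(\omega-m\Omega_H)/\kappa .
\end{equation}
To any nonzero ingoing solution we associate a nonzero distributional solution of Eq.~\eqref{uv} that is supported in $x\ge\eps$ and equals a multiple of the given solution, possibly zero, for $x>\eps$. Unless $\alpha_H$ is a negative integer, we replace each power $(x-\eps)^{\alpha_H+j}$ by the distribution $(x-\eps)_+^{\alpha_H+j}$.

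For $\alpha_H=-j_0$, with $j_0$ a positive integer, we adapt the dimension count of Ref.~\cite{Hintz}. If the solution has a pole, the difference of its boundary values from above and below the real axis is a nonzero solution supported at $x=\eps$. Otherwise we extend it by zero, which produces a source proportional to $\delta(x-\eps)$ in the first equation only. Consider pairs $(u,v)$ that are combinations of the derivatives $\delta^{(j)}(x-\eps)$, with $j\le j_0-2$ for $u$ and $j\le j_0-1$ for $v$. In the second equation, $v=\delta^{(j)}$ produces the leading term $2\eps(j_0-1-j)\delta^{(j)}$. The system therefore maps these pairs to sources of orders at most $j_0-1$ and $j_0-2$, a space of the same dimension. Either this map has a kernel, or it is onto and we can cancel the source.

For $\Im[\omega(z+1)]>|\omega|$ the transform of the distribution converges on the real $x$ axis. It is nonzero, because $v=0$ would force $u=0$, and it decays exponentially along $\arg z=\pi/2-\arg\omega$. We continue it at large $|z|$ to the positive axis by turning the far end of the $x$ contour in the opposite sense, avoiding the interval $(-\infty,\eps]$. The contour then ends along $\arg x=\pi/2-\arg\omega$. For an outgoing solution the integrand there is $e^{i\omega(z+2)x}$ times a power, so $V$ is analytic for $\Re z>-2$. This proves Eq.~\eqref{bc}.

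Conversely, suppose that Eq.~\eqref{master} has a nonzero solution obeying Eq.~\eqref{bc}. We apply the construction to any nonzero ingoing solution. The decaying solution at infinity is unique up to scale, so $V$ is analytic at $z=0$. Suppose first that the distribution is nonzero for $x>\eps$. If it were not outgoing, $e^{i\omega x}v$ would be asymptotic to a nonzero multiple of a power of $x$ along the contour. A high derivative of $V$ would then diverge as $z\downarrow0$, so the solution must be outgoing.

If instead the distribution is supported at $x=\eps$, its coefficients define the polar part of a meromorphic local solution. The remaining Taylor coefficients can be solved for, since neither exponent is positive. In that case no solution contains a logarithm and every solution is ingoing, including the outgoing one.

\medskip
{\it Boundary conditions for $\eps=0$.---}
Here $E=x^\beta e^{-ik/x}$, and we assume $\omega_I\le0$ and $k\neq0$. The point $x=0$ is an irregular singularity, with solutions $(f,g)$ of size $E^{\pm1}$. The ingoing condition selects $E^{-1}$. Thus $u$ and $v$ are $e^{2ik/x}$ times a power of $x$, throughout the closed sector in which this exponential is bounded~\cite{Olver}.

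We integrate along a simple path in $|\arg x|\le\pi/4$ that leaves the origin along $\arg x=\frac12\arg(-ik)$ and reaches infinity along $\arg x=-\frac12\arg(-i\omega)$. The integrand decays exponentially at both ends. This holds for $z$ near $0$, and for $z$ between the positive axis and the ray $\arg z=\pi/2-\arg\omega$. Hence $V$ is analytic at $z=0$. It is also bounded on that ray, so $\Phi$ is the decaying solution there.

To see that $V\ne0$, note that on the ray $V=\int e^{-|\omega z|x}e^{i\omega x}v\,dx$. Suppose this vanishes. Multiplying by $e^{|\omega z|x'}$ and integrating over $|\omega z|$ gives $\int e^{i\omega x}v\,dx/(x-x')=0$ for $\Re x'<0$. This Cauchy integral then vanishes on the whole complement of the path, which is connected. Its jump across the path gives $v=0$, and Eq.~\eqref{uv} gives $u=0$.

\medskip
{\it The threshold solution.---}
At $\eps=k=0$, substitution shows that Eq.~\eqref{UV} is solved by $V=F_1+QF_2$ and $\omega U=(QF_1+F_2)'$ whenever
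\begin{equation}
zF_1'=4i\omega F_1-(s/Q-2iQ\omega+\lambda)F_2,\qquad
(z+2)F_2'=2sF_2+(s/Q-2iQ\omega-\lambda)F_1 .
\end{equation}
Eliminating $F_1$ gives $(z\partial_z-4i\omega)[(z+2)\partial_z-2s]F_2=[\nu^2-(s-2i\omega)^2]F_2$. The solution analytic at $z=0$ is
\begin{equation}
F_2={}_2F_1(-\beta-\nu,-\beta+\nu;-4i\omega;-z/2),\qquad V\propto(z+2)F_2'-(s+2iQ^2\omega+Q\lambda)F_2 .
\end{equation}
For $\nu=i\delta$, the hypergeometric connection formula~\cite{DLMF} gives, up to a common factor,
\begin{equation}
c_\pm=\frac{2^{\mp\nu}\,\Gamma(\pm2\nu)\,(\pm\nu-Q\lambda_0+2ia_0^2\omega_0)}{\Gamma(\pm\nu-\frac32-2i\omega_0)\,\Gamma(\pm\nu+\frac32-2i\omega_0)} .
\label{cpm}
\end{equation}
Equation~\eqref{nu} implies $|{\pm i\delta}-Q\lambda_0+2ia_0^2\omega_0|^2=a_0^2[\frac94+(\delta\pm2\omega_0)^2]$, so both coefficients are nonzero. This identity and $|\Gamma(\frac12+iy)|^2=\pi/\cosh\pi y$ give Eq.~\eqref{modulus}.

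\section{Proof of the Damping Bound}

Suppose that Result~2 is false. By Result~1, there is then a sequence of black holes with $Q\le Q_0$, and of nonzero solutions of Eqs.~\eqref{master} and~\eqref{bc}, such that
\begin{equation}
0<\omega_I=o(\eps).
\end{equation}
We pass to subsequences freely. The symbols $o$, $O$, $\lesssim$ and $\asymp$ refer to this sequence, with constants independent of its index.

We use only Eqs.~\eqref{expect}--\eqref{positive} and the boundedness of $\gamma_1$, $\langle\cB\rangle$ and $\langle\cC\rangle$. This boundedness is the only place where $Q_0$ enters. Complex conjugation sends $\omega$ to $-\bar\omega$ and reverses the signs of $m$, $\langle\cB\rangle$ and $\langle\cC\rangle$, so we may assume $-\pi/2\le\arg\omega<0$. The poles of $W$ lie in a fixed compact interval of the negative axis, and all of our paths keep a fixed distance from it. On these paths,
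\begin{equation}
|h|\lesssim(J+|\omega|)\frac{|z|}{(1+|z|)^2},\qquad |\partial_z^2h|\lesssim\frac{J+|\omega|}{(1+|z|)^3}.
\label{hbound}
\end{equation}

{\it The solution near $z=0$.---}
If $|\omega|\gtrsim1$, then $\arg\omega\to0$. We claim that in this situation, for a small constant $c_1$,
\begin{equation}
\left|\Phi_t/\Phi+2i\omega\right|\le\tfrac12|\omega|\qquad\text{for}\qquad |z|\le z_1=\frac{c_1|\omega|^2}{J^2+|\omega|^2}.
\label{left}
\end{equation}
The function $y=\Phi_t/\Phi+2i\omega$ obeys $zy'-4i\omega y=4\omega^2-W-y^2$. We solve this in power series without constant term, with the norm $\sum_j|y_j|z_1^j$. The inverse of the left side has norm at most $1/(4\omega_R)\le1/(3|\omega|)$. The function $4\omega^2-W$ vanishes at $z=0$ and is $O(J^2+|\omega|^2)$ on $|z|=1$, so its norm is at most $|\omega|^2$ if $c_1$ is small. The iteration is then a contraction of the ball of radius $|\omega|/2$. Its fixed point belongs to the solution in Eq.~\eqref{bc}, which is unique because $4i\omega$ is not an integer. This proves the claim.

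We now derive a contradiction in each of four cases, which together cover all possibilities.

\medskip
{\it Case 1: $\omega/J\to0$.---}
By Eqs.~\eqref{mbound} and~\eqref{pencil}, $|\omega|^2+|\omega k|=o(J^2)$ and
\begin{equation}
W=\eps^2\omega^2z^2+2\omega kz+4\omega^2-W_0+o(J^2)|\xi| .
\end{equation}
Equations~\eqref{positive} and~\eqref{hbound} give $W_0\gtrsim J^2\xi$ for $z>0$. We apply Eq.~\eqref{identity} with a constant multiplier $\mu=e^{-i\vartheta}$, where $0<\vartheta\le\pi/2$, along a path with three legs. The first leg runs radially out to a large fixed radius $Z$. The second is the spiral $\dot t=e^{i\vartheta/2}$, followed until $\arg(\omega z)=\vartheta$. The third runs radially to infinity, where $\Phi$ decays. On radial legs $\dot t=1$. The coefficient of $|\dot\Phi|^2$ is positive on all three. It therefore suffices to show that $\Im(\mu\Phi_t/\Phi)<0$ at the starting point and that $\Im(\mu\dot tW)>0$ everywhere.

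If $\omega\to0$, we take $\vartheta=\pi/2$ and start at $z=J^{-2}$. In the variable $J^2z\in[0,1]$, the equation for $F=z^{2i\omega}\Phi$ converges to an equation $F_{tt}=\widetilde WF$, where $\widetilde W$ is analytic, vanishes at the origin and is positive on $(0,1]$. The regular solution with $F(0)=1$ is increasing, so $\Re(\Phi_t/\Phi)>0$ at the starting point. On the first leg, $-\Re W=W_0-o(J^2\xi)>0$.

If $|\omega|\gtrsim1$, then $J\to\infty$. We start at $z=z_1e^{-i\pi/4}$, where Eq.~\eqref{left} gives the required sign for small $\vartheta$. On the first leg,
\begin{equation}
\Im(\mu W)=J^2|\xi|\,[\sin(\vartheta+|\arg\xi|)+o(1)]-4|\omega|^2[\sin\vartheta+o(1)].
\end{equation}
For $|z|\le1$ we have $\pi/8\le|\arg\xi|\le\pi/4$ and $J^2|\xi|\ge c_1|\omega|^2/4$, so this is positive once $\vartheta$ is fixed much smaller than $c_1$. For $|z|\ge1$ it is positive because $\omega/J\to0$.

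In both situations $W=-J^2[1+O(1/Z)+o(1)]$ on the second leg, so $\Im(\mu\dot tW)>0$ there if $Z$ is large. On the third leg the real part of $k$ drops out, and
\begin{equation}
\Im(\mu W)\ge\eps^2|\omega z|^2\sin\vartheta-4\omega_I|\omega z|+\tfrac12J^2\sin\vartheta .
\end{equation}
This is positive because $\omega_I=o(\eps)$ and $J\ge3/2$. Case~1 is therefore impossible.

\medskip
{\it The remaining frequencies.---}
From now on $J\lesssim|\omega|$. Then $\omega_R\asymp|\omega|\gtrsim1$, and Eq.~\eqref{left} holds with $z_1\asymp1$. Put $\varpi=\eps\omega_R$. We compare $W$ with the potential $P=-W_0+\omega_RW_1+\omega_R^2W_2$, which is real on the positive axis. Explicitly,
\begin{equation}
P=\varpi^2z^2+Bz-\nu_R^2+\frac{2\Lambda_R}{z+2}+h_R,\qquad
|W-P|=o(1)\,\varpi\,(1+|z|+\eps^2|z|^2).
\label{P}
\end{equation}
Here $B=2\omega_R[(2-Q^2)\omega_R-am]$ and $\nu_R^2=\Lambda_R-4\omega_R^2$, while $\Lambda_R$ and $h_R$ are obtained by putting $\omega_R$ for $\omega$ in Eq.~\eqref{expect}. Note that $|B|+|\Lambda_R|\lesssim\omega_R^2$, that $\eps^2\lesssim\varpi$, and that $h_R$ obeys Eq.~\eqref{hbound}. By Eq.~\eqref{mbound},
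\begin{equation}
\Lambda_R\ge(J-a\Sigma\omega_R)^2-O(\omega_R).
\label{carter}
\end{equation}
If $\omega_R\to\infty$, we may therefore assume that either $\Lambda_R=o(\omega_R^2)$ or $\Lambda_R\asymp\omega_R^2$.

\medskip
{\it Case 2: $\omega_R\to\infty$ and $\Lambda_R=o(\omega_R^2)$.---}
Equations~\eqref{carter} and~\eqref{mbound} give $am\le a^2\omega_R+o(\omega_R)$. Since $2-Q^2-a^2\ge1$, it follows that $B\ge\omega_R^2$. On the ray $\arg z=\pi/4$, $|z|\ge z_1$, we then have
\begin{equation}
\Im W=\big(\varpi^2|z|^2+B|z|/\sqrt2\,\big)\,[1+o(1)]>0 .
\end{equation}
Equation~\eqref{identity} with $\mu=1$ contradicts Eq.~\eqref{left}.

\medskip
{\it Case 3: a semiclassical barrier.---}
Suppose that $\omega_R\to\infty$ and $\Lambda_R\asymp\omega_R^2$. For real $\rho\ge0$, Eq.~\eqref{hbound} gives
\begin{equation}
P''(\rho)\asymp\varpi^2+\frac{\omega_R^2}{(\rho+2)^3},
\label{convex}
\end{equation}
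and $|P''(z)|\lesssim P''(|z|)$ for $|\arg z|\le1$. Thus $P$ is convex. Let $z_0\ge0$ be its minimizer on $[0,\infty)$, and put
\begin{equation}
P_0=P(z_0),\qquad H^2=|P_0|+(1+z_0)^2P''(z_0).
\end{equation}
Case~3 is the case $H\to\infty$. We treat it with a complex deformation along an escape function, a standard device in resonance theory~\cite{HS}. The choice of scale $S$ below is what makes the estimate uniform in $\eps$. With $\rho=e^\tau\ge z_1$ and a small constant $\alpha>0$, we take
\begin{equation}
t=\tau+i\alpha X,\qquad X=\frac{\rho-z_0}{\rho+S},\qquad S=1+z_0+\frac1\varpi,\qquad \mu=1-i\alpha\left(1\mp\tfrac14\right)\dot X,
\end{equation}
with the upper sign if $P_0\ge0$ and the lower sign otherwise. We have $|X|\le1$, $\dot X=\rho(S+z_0)/(\rho+S)^2\le\frac12$ and $|\ddot X|\le\dot X$. Convexity gives
\begin{equation}
D:=X\rho P'(\rho)\ge\frac{\rho}{\rho+S}\,[P(\rho)-P_0]\ge\tfrac12\dot X\,[P(\rho)-P_0].
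\label{D}
\end{equation}

Next, $|X|\rho\le\min(\rho,|\rho-z_0|)$, and $P''$ varies by a bounded factor on $[\rho/2,2\rho]$. It follows that $|X|\rho P''(\rho)\lesssim|P'(\rho)|$. Taylor's theorem therefore gives $P(\rho e^{i\alpha X})=P(\rho)+i\alpha D+O(\alpha^2D)$. We also have $\Re(\mu\dot t)=1+O(\alpha^2)$ and $\Im(\mu\dot t)=\pm\alpha\dot X/4$. For small $\alpha$, Eq.~\eqref{D} now implies
\begin{equation}
-\Im(\mu/\dot t)\ge\alpha\dot X,\qquad
\Im(\mu\dot tW)\ge\frac\alpha4\big(\dot X|P_0|+D\big)-2|W-P| .
\end{equation}
The integral of the right side of Eq.~\eqref{identity} is thus at least
\begin{equation}
\frac\alpha4\,\cE-O(1)\int\dot X|\dot\Phi||\Phi|\,d\tau-o(1)\int\varpi(\rho+\eps^2\rho^2)|\Phi|^2d\tau,\qquad
\cE=\int\Big[\dot X|\dot\Phi|^2+\big(\dot X|P_0|+D\big)|\Phi|^2\Big]d\tau .
\label{lower}
\end{equation}
These integrals converge because $\arg(\omega z)\to\alpha+o(1)$ along the path.

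It remains to show that both error terms are $o(\cE)$. Let $\tau_0=\ln z_0$, which may be $-\infty$. By Eq.~\eqref{convex}, for $\rho\ge z_1$,
\begin{equation}
|P_0|+P(\rho)-P_0\gtrsim H^2\min(1,|\tau-\tau_0|^2).
\end{equation}
On any unit interval the uncertainty inequality
\begin{equation}
H\int|\Phi|^2d\tau\lesssim\int\Big[|\dot\Phi|^2+H^2\min(1,|\tau-\tau_0|^2)|\Phi|^2\Big]d\tau
\end{equation}
holds. It is a pointwise bound where $|\tau-\tau_0|\ge H^{-1/2}$, and follows from Poincar\'e's inequality on the remainder. Since $\dot X$ varies by a bounded factor on unit intervals, we can sum with this weight and use Eq.~\eqref{D} to find
\begin{equation}
H\int\dot X|\Phi|^2d\tau\lesssim\cE .
\label{uncertainty}
\end{equation}
The first error term is therefore $O(H^{-1/2}\cE)$.

For the second, $P'(\rho)\ge2\varpi^2\rho-O(\omega_R^2)$ implies $\eps^2z_0\lesssim1$, and hence $\eps^2S\lesssim1$. Also $\varpi S=1+\varpi(1+z_0)\lesssim H$. For $\rho\le2S$ we have $\dot X\asymp\rho/S$, so
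\begin{equation}
\varpi(\rho+\eps^2\rho^2)\lesssim\varpi S\dot X\lesssim H\dot X .
\end{equation}
For $\rho\ge2S$ we have $\varpi\rho\ge1$ and $\rho-z_0\ge\rho/2$, so
\begin{equation}
\varpi(\rho+\eps^2\rho^2)\lesssim\varpi^2\rho^2\lesssim P(\rho)-P_0\lesssim D .
\end{equation}
With Eq.~\eqref{uncertainty}, these bounds show that the second error term is $o(\cE)$. The expression~\eqref{lower} is then positive, so $\Im(\mu\Phi_t\bar\Phi)>0$ at $|z|=z_1$. For small $\alpha$ this contradicts Eq.~\eqref{left}.

\medskip
{\it Case 4: bounded $\omega_R$ or bounded $H$.---}
Either $\omega_R$ is bounded, or we are in the setting of Eq.~\eqref{convex} with $H$ bounded. Define $z_2>0$ by $\varpi^2z_2^2+|B|z_2=1$. In both situations
\begin{equation}
z_2\gtrsim\omega_R^2,\qquad \nu_R^2=O(1).
\label{walls}
\end{equation}
This is clear for bounded $\omega_R$. For bounded $H$, Eq.~\eqref{convex} gives $z_0\gtrsim\omega_R^2$ and $\varpi z_0\lesssim1$. Then $P'(z_0)=0$ gives $|B|z_0\lesssim1$, so $z_2\gtrsim z_0$, and $P_0=O(1)$ bounds $\nu_R^2$. Since $\varpi z_2\le1$, Eq.~\eqref{P} also gives $|W-P|=o(1)|z|/z_2$ for $1\lesssim|z|\lesssim z_2$.

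Write $d=(|\Phi|^2+|\Phi_t|^2)^{1/2}$. We proceed in four steps.

(i) There is a real point $z_*\le z_2$, with $z_*\asymp\omega_R^2$, at which
\begin{equation}
-\cF(z_*)\gtrsim d(z_*)^2 .
\label{leftflux}
\end{equation}
For bounded $\omega_R$ this is Eq.~\eqref{left} at $z_*=\min(z_1,z_2)$. Otherwise we take $z_*=c_2\omega_R^2$ with a small constant $c_2$. We follow the ray $\arg z=-\pi/4$ from $|z|=z_1$ to $|z|=z_*$, and then the arc $\dot t=i$ up to the real axis. On this path
\begin{equation}
W=\frac{2\Lambda_R}{z+2}\,[1+O(c_2)+o(1)].
\end{equation}
So $\Im W>0$ on the ray, while $\Re W\asymp|W|\asymp1$ on the arc. Equations~\eqref{identity} and~\eqref{left} with $\mu=1$ give $-\cF(z_*)\gtrsim\int_{\rm arc}d^2\,d\tau$. Gronwall's inequality on the arc yields Eq.~\eqref{leftflux}.

(ii) The flux is almost conserved between $z_*$ and $z_2$. We normalize $d(z_*)+d(z_2)=1$, and let $\nu_R^2\to\nu_\infty^2$. On the real interval from $t_*=\ln z_*$ to $t_2=\ln z_2$,
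\begin{equation}
|W+\nu_R^2|\lesssim e^{t_*-t}+e^{t-t_2},\qquad |\Im W|=o(1)\,e^{t-t_2}.
\label{middle}
\end{equation}
If $\nu_\infty^2\le0$, the propagator of $\Phi_{tt}=\nu_R^2\Phi$ is $O(e^{|t|/3})$, and Gronwall's inequality gives
\begin{equation}
d\lesssim\min\big\{d(z_*)\,e^{(t-t_*)/3},\ d(z_2)\,e^{(t_2-t)/3}\big\}.
\label{gronwall}
\end{equation}
If $\nu_\infty^2>0$, then $\Re W<0$ outside two end intervals of bounded length. Where $\Re W<0$ the function $|\Phi|^2$ is convex, so $|\Phi|\lesssim1$ on the whole interval. In either case
\begin{equation}
\cF(z_2)-\cF(z_*)=-\int_{t_*}^{t_2}\Im W\,|\Phi|^2dt\to0 .
\label{conserved}
\end{equation}

(iii) The limiting flux at $z_2$ is nonnegative. In the variable $\hat z=z/z_2$, the potential converges on compact subsets of the quadrant $0\le\arg\hat z\le\pi/2$, $\hat z\neq0$, to a real rational function
\begin{equation}
W_\infty=\hat A\hat z^2+\hat B\hat z+O(1)\quad(\hat z\to\infty),\qquad \hat A\ge0,\quad\hat A+|\hat B|=1 .
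\end{equation}
The solutions converge to a solution $\Phi_\infty$, possibly zero. On the ray $\hat z=i\rho$, $\rho\ge1$, choose $\mu=e^{-i\pi/4}$ if $B\ge0$ and $\mu=e^{-3i\pi/4}$ if $B<0$. Equations~\eqref{P} and~\eqref{walls} give
\begin{equation}
\Im(\mu W)\ge\tfrac12\big(\varpi^2z_2^2\rho^2+|B|z_2\rho\big)-O(1)\ge\tfrac12\rho-O(1).
\end{equation}
Equation~\eqref{identity} then bounds $\int_1^\infty|\Phi|^2d\rho/\rho$ uniformly. By Fatou's lemma $\Phi_\infty$ is square-integrable on this ray, so it is a multiple of the solution that decays there. As in Eq.~\eqref{asym}, on the positive axis this solution is a wave with positive flux if $\hat A>0$ or $\hat B>0$, and it decays otherwise. Hence $\lim\cF(z_2)\ge0$.

(iv) Equations~\eqref{leftflux} and~\eqref{conserved} now force $d(z_*)\to0$. Thus $d(z_2)\to1$ and $\Phi_\infty\ne0$. By Gronwall's inequality this is possible only if $t_2-t_*\to\infty$, and then $W_\infty=\hat A\hat z^2+\hat B\hat z-\nu_\infty^2$ exactly.

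If $\nu_\infty^2>0$, step (ii) shows that $\Phi_\infty$ is bounded as $\hat z\to0$. If $\nu_\infty^2\le0$, consider $I=|\Phi_t|^2-\nu_R^2|\Phi|^2$, which obeys $|I_t|\le|W+\nu_R^2|\,d^2$. Equations~\eqref{middle} and~\eqref{gronwall} give
\begin{equation}
|I(t)|\lesssim d(z_*)^2+e^{(t-t_2)/3}.
\end{equation}
So $|\partial_t\Phi_\infty|^2-\nu_\infty^2|\Phi_\infty|^2\to0$ as $\hat z\to0$. For $\nu_\infty^2<0$ no nonzero solution has this property, and for $\nu_\infty=0$ it excludes the logarithmic solution.

We are left with $\nu_\infty\ge0$, and with $\Phi_\infty$ equal to $\hat z^{\nu_\infty}$ times an entire function. We multiply its equation by $\bar\Phi_\infty$, integrate along the whole ray $\hat z=i\rho$, and take the real part. The boundary terms vanish and $\hat B$ drops out, leaving
\begin{equation}
\int_0^\infty\Big[|\rho\,\partial_\rho\Phi_\infty|^2+(\hat A\rho^2+\nu_\infty^2)|\Phi_\infty|^2\Big]\frac{d\rho}{\rho}=0 .
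\end{equation}
So $\Phi_\infty$ is constant on the ray, and since it decays there it is zero. This contradiction disposes of the last case and proves Result~2.

\end{document}
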